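# Harmonic metrics, determinants with varying complex weights and the large $N$ asymptotics of the characters of $U(N)$

Claude

*Autonomous unpublished manuscript*

**Abstract**

We study determinants whose size at order $e^{N^2}$ is decided by cancellations, and for which no Riemann–Hilbert problem of bounded size is available.

In Part I we use harmonic metrics on flat bundles to construct a substitute for the $G$-function in arbitrary rank.

In Part II we let the rank grow. For every complex polynomial $V$ and every choice of contours, we obtain the exponential order of the largest minor of the moment matrix of $e^{-NV}$ with prescribed densities of rows and columns.

In Part III we prove that $N^{-2}\log|\chi_\lambda(U)|$ converges, for almost all highest weights and almost all unitary matrices with given limiting densities, to a functional of the two densities. Gross–Matytsin and Kazakov–Wynter conjectured that such a functional exists. Tate and Zelditch showed that it cannot exist for all sequences, and left open whether it exists generically.

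## 1 Introduction and summary

Let $V$ be a complex polynomial, let $\Gamma_j$ be finitely many contours joining sectors at infinity in which $\Re V\to+\infty$, and let $\varkappa_j\in\mathbb C$. Put
$$
\mu_k=\int_\varkappa x^ke^{-NV(x)}dx,\qquad \int_\varkappa:=\sum_j\varkappa_j\int_{\Gamma_j}. \tag{1.1}
$$
The orthogonal polynomials of this varying complex weight are built from minors of the matrix $(\mu_{j+k})$. The integrand oscillates, so the size of these minors cannot be read off from its modulus. Bertola and Mo [1] showed that the asymptotics is controlled by the $G$-function of an admissible Boutroux curve. The existence of the curve for a given potential is proved in [2], and the potential-theoretic counterpart is the theory of $S$-curves [3, 4].

These results depend on the rows and columns of the minors being consecutive. A bounded number of displaced rows is understood for a fixed weight on the circle [5, 6]. If the rows form a set of density $1/2$, say, there is in general no Riemann–Hilbert problem of bounded size. This paper treats that regime. Its best known instance is the asymptotics of characters, with which we begin.

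### 1.1 Characters of the unitary group

We encode a highest weight $\lambda$ of $U(N)$ by the set $\Lambda=\{\lambda_j+N-j\}$. If $U$ has eigenvalues $x_1,\dots,x_N$ on the unit circle $\mathbb T$, then
$$
|\chi_\Lambda(U)|=\frac{|D_\Lambda(x)|}{\prod_{i<j}|x_i-x_j|},\qquad D_\Lambda(x):=\det(x_i^k)_{i\le N,\,k\in\Lambda}.
$$
Fix an integer $L\ge1$ and let $I_N=\{0,\dots,LN-1\}$. Translating $\Lambda$ does not change $|\chi_\Lambda|$, so we take $\Lambda\subset I_N$.

A **profile** is a measurable function $\rho:[0,L]\to[0,1]$. We write $\Lambda_N\to\rho$ if $N^{-1}\sum_{k\in\Lambda_N}\delta_{k/N}\to\rho(\xi)d\xi$ weakly. We write $U_N\to\sigma$ if the empirical measures of the eigenvalues converge to $\sigma$.

Gross and Matytsin [7] and Kazakov and Wynter [8] conjectured that $\chi_{\Lambda_N}(U_N)$ behaves like $e^{N^2F_0(\rho,\sigma)}$ for some functional $F_0$. They obtained this by continuing Matytsin's asymptotics of spherical integrals [9] to imaginary arguments. For positive arguments there are no cancellations, and the asymptotics follows from the theorem of Guionnet and Zeitouni [10]; see also [11, 12]. Small complex arguments are treated by Novak [13].

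On the unitary group the conjecture is false as stated. Tate and Zelditch [14] showed that the character at the $N$-th roots of unity can be made to vanish without changing the profile. They recorded Kazakov's questions of whether the failure is special to roots of unity and whether the conjecture is generically correct, and they asked for a probabilistic framework. To our knowledge these questions have remained open.

For a Hilbert–Schmidt operator $T$ put
$$
\mathcal Z_N(T):=\frac1{2N^2}\log\det(1+T^*T).
$$
For real continuous functions $\psi$ on $[0,L]$ and $\varphi$ on $\mathbb T$ define
$$
T_N(\psi,\varphi):\ell^2(I_N)\to L^2(\mathbb T),\qquad e_k\mapsto e^{N\psi(k/N)}z^ke^{N\varphi(z)} .
$$
We will prove that $W(\psi,\varphi):=\lim_N\mathcal Z_N(T_N(\psi,\varphi))$ exists. With $\Sigma(\sigma)=\iint\log|x-y|\,d\sigma(x)d\sigma(y)$, set
$$
\mathcal F(\rho,\sigma):=\inf_{\psi,\varphi}\Big[W(\psi,\varphi)-\int\psi\rho\,d\xi-\int\varphi\,d\sigma\Big],\qquad F(\rho,\sigma):=\mathcal F(\rho,\sigma)-\tfrac12\Sigma(\sigma). \tag{1.2}
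$$

Suppose $\int\rho=1$. A **random highest weight with profile $\rho$** is obtained by including each $k\in I_N$ independently with probability $\rho_k=N\int_{k/N}^{(k+1)/N}\rho$, and conditioning on $|\Lambda|=N$.

**Theorem 1.1.** *Let $\rho$ be a profile of mass one and $\sigma$ a probability measure on $\mathbb T$ with bounded density. Then $F(\rho,\sigma)$ is finite, and the following hold.*

1. *For all sequences $\Lambda_N\to\rho$ and $U_N\to\sigma$,*
$$\limsup_N N^{-2}\log|\chi_{\Lambda_N}(U_N)|\le F(\rho,\sigma).$$
2. *Almost every sequence $\Lambda_N$ of random highest weights with profile $\rho$ has the following property, simultaneously for all such $\sigma$. If the eigenvalues of $U_N$ are independent with law $\sigma$, then*
$$N^{-2}\log|\chi_{\Lambda_N}(U_N)|\longrightarrow F(\rho,\sigma)\quad\text{in }L^1 .$$
3. *For the same sequences, the empirical measure of the eigenvalues under the probability measure $|\chi_{\Lambda_N}(U)|^2dU$ satisfies a large deviation principle with speed $N^2$ and convex rate function $-2\mathcal F(\rho,\cdot)$.*
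4. *We have $F(\rho,\sigma)\le-\frac12\Sigma(\sigma)$. Equality holds if and only if $\rho\,d\xi$ and $\sigma$ are the marginals of a measure $f\,d\xi\,d\theta/2\pi$ on $[0,L]\times\mathbb T$ with $0\le f\le1$.*

The words "almost every" cannot be removed from statement 2. Example 5.1 gives highest weights that have a different exponent even for random $U$.

The theorem concerns the modulus of the character, and it identifies the exponent through (1.2) and the construction of Part II. We do not prove the expression in terms of the Hopf equation proposed in [7, 8].

If $\rho$ takes only the values $0$ and $1$, statements 2 and 3 hold for every $\Lambda_N\to\rho$ (Remark 5.1). For instance, the character of the rectangular diagram $(n^m)$ is the $n\times n$ Toeplitz determinant of the varying complex weight $z^{-m}\prod_i(1+x_iz)$. This is a problem of the type studied in [1], for a potential with $N$ logarithmic singularities.

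### 1.2 Minors of the moment matrix

The same method applies to (1.1), with no genericity assumption on $V$ or $\varkappa$.

**Theorem 1.2.** *For all real continuous $\psi,\varphi$ on $[0,L]$ the limit*
$$
W_V(\psi,\varphi)=\lim_N\mathcal Z_N\Big(\big(e^{N\psi(j/N)}\mu_{j+k}\,e^{N\varphi(k/N)}\big)_{j,k\in I_N}\Big)
$$
*exists. If $|\Lambda_N|=|\Lambda'_N|$, $\Lambda_N\to\rho$ and $\Lambda_N'\to\rho'$, then*
$$
\limsup_N\frac1{N^2}\log\big|\det(\mu_{j+k})_{j\in\Lambda_N,\,k\in\Lambda'_N}\big|\le\inf_{\psi,\varphi}\Big[W_V(\psi,\varphi)-\int\psi\rho-\int\varphi\rho'\Big].
$$
*For any two profiles of equal mass there are such sequences for which the limit exists in $[-\infty,\infty)$ and equality holds.*

### 1.3 A substitute for the $G$-function

An arbitrary weight on the frequencies $k$ can be approximated by a sum of $p$ Hardy spaces. This gives a boundary value problem of rank $p$, and $p$ must grow as the approximation improves. We therefore cannot start from a curve, as is done in [1].

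Instead we compare the solution with a **harmonic metric** having the same boundary values. Harmonic metrics at different values of $N$ can be compared by contracting along geodesics, and this gives convergence.

The connection between large-parameter Riemann–Hilbert problems and harmonic maps is due to Katzarkov, Noll, Pandit and Simpson [15]. Lemma 3.1 is a weak form of the asymptotic decoupling of Hitchin's equations; much stronger forms are due to Mochizuki [16] and to Sagman and Smillie [17]. The comparison of metrics uses Donaldson's distance function [18]. Proposition 4.1 is a vector-valued analogue, in one variable, of the volume asymptotics of Berman and Boucksom [19]. Its proof adapts the construction of Leja points [20].

Part II controls only the best set $\Lambda$ with a given profile. In Part III we show that a random set does as well, because the effect of adding one frequency is continuous in the Hamming distance and hence concentrated. This use of one-site increments resembles an argument in coding theory [21].

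## 2 Notation and main tools

The letter $C$ denotes constants independent of $N$. The circle $\mathbb T$ carries the measure $d\theta/2\pi$. We write $D=\{|z|<R\}$ with $R>1$, and $H^2$ for its Hardy space with the normalized boundary norm. The singular values of $T$ are $a_1(T)\ge a_2(T)\ge\dots$.

### 2.1 Metrics on flat bundles

Let $E$ be a flat complex vector bundle of rank $p$ on a planar domain. A frame or covector is **parallel** if it is constant for the flat structure.

In a parallel frame a Hermitian metric is a map into the positive matrices. These form a complete simply connected manifold of nonpositive curvature. Its distance is $d(h,k)=(\sum c_i^2)^{1/2}$, where $e^{c_i}$ are the eigenvalues of $k^{-1}h$. A metric $k$ thus has an energy $\mathcal E(k)=\int|\nabla k|^2$ and a tension field $\tau(k)$. It is **harmonic** if $\tau(k)=0$.

A metric also has a Chern curvature $\mathcal R(k)=\partial_{\bar z}(k^{-1}\partial_zk)$. It is **Chern-flat** if $\mathcal R(k)=0$, that is, if it has local holomorphic orthonormal frames. We use three standard facts.

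* **(M1)** For a covector $\ell\ne0$, the function $h\mapsto\log|\ell|_h$ is $1$-Lipschitz and convex along geodesics.

* **(M2)** Put $\mathfrak d(h,k)=\log\frac1{2p}(\operatorname{tr}k^{-1}h+\operatorname{tr}h^{-1}k)$. Then $0\le\mathfrak d\le d\le\sqrt p\,(\mathfrak d+\log2p)$. If $h$ is Chern-flat, then $\Delta\mathfrak d(h,k)\ge-C|\mathcal R(k)|$. This is the curvature inequality for the logarithm of the norm of a holomorphic section, applied to the identity maps between $(E,h)$ and $(E,k)$; compare [18].

* **(M3)** On a smooth bounded domain, any smooth boundary values are taken by a unique energy-minimizing metric $k$, which is smooth and harmonic. For every smooth $k'$ we have $\Delta d(k,k')\ge-|\tau(k')|$ in the sense of distributions. If $k'=k$ on the boundary, then $\int|\nabla d(k,k')|^2\le2(\mathcal E(k')-\mathcal E(k))$. See [18, 22, 23, 24].

### 2.2 Determinants

Let $T$ have rank $O(N)$ and norm at most $e^{CN}$. The min-max principle for singular values gives the following.

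* **(D1)** Multiplying $T$ on either side by $M$ with $\|M^{\pm1}\|\le e^{\varepsilon N}$ changes $\mathcal Z_N$ by $O(\varepsilon)$.
* **(D2)** Adding an operator of rank $O(\varepsilon N)$ and norm at most $e^{CN}$ changes $\mathcal Z_N$ by $O(\varepsilon)$.
* **(D3)** Adding an operator of bounded Hilbert–Schmidt norm changes $\mathcal Z_N$ by $o(1)$.

For a determinantal point process with Hermitian kernel, the variance of $\sum g(x_i)$ is at most $\|g\|_\infty^2$ times the expected number of points [25]. This bound supplies the second hypothesis of the following variant of the Gärtner–Ellis theorem.

**Lemma 2.1.** *Let $P_N$ be finite measures on the set of positive measures $\alpha$ of mass at most $C$ on a compact metric space. Suppose that for all continuous $f,g$:*

* *$Z_N(f)=\frac1{2N^2}\log\int e^{2N^2\langle f,\alpha\rangle}dP_N$ has a finite limit $Z(f)$;*
* *under the probability measure proportional to $e^{2N^2\langle f,\alpha\rangle}P_N$, the variance of $\langle g,\alpha\rangle$ is at most $C\|g\|_\infty^2/N$.*

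*Then the upper and lower limits of $\frac1{2N^2}\log P_N(O)$ both tend to $v=\inf_f[Z(f)-\langle f,\alpha_0\rangle]$ as the neighborhood $O$ shrinks to $\alpha_0$.*

**Proof.** The upper bound is Chebyshev's inequality. For the lower bound assume $v>-\infty$. The set $O$ contains a set $\{|y(\alpha)|<\delta\}$, where $y(\alpha)=(\langle f_i,\alpha-\alpha_0\rangle)_{i\le r}$.

The functions $\zeta_N(t)=Z_N(\sum t_if_i)-\sum t_i\langle f_i,\alpha_0\rangle$ are uniformly Lipschitz on $\mathbb R^r$, and they converge to a function $\zeta\ge v$. Let $t_N$ minimize $\zeta_N(t)+\varepsilon|t|^2$. The $t_N$ are bounded, so
$$\zeta_N(t_N)\ge v-o(1),\qquad \varepsilon|t_N|^2\le\zeta(0)-v+o(1).$$
Under the measure tilted by $t_N$, the mean of $y$ is $\nabla\zeta_N(t_N)=-2\varepsilon t_N=O(\sqrt\varepsilon)$. With tilted probability at least $1/2$, $y$ is within $o(1)$ of this mean. For small $\varepsilon$, on that event $\alpha\in O$ and $t_N\cdot y\le o(1)$. Removing the tilt gives $P_N(O)\ge\frac12e^{2N^2(v-o(1))}$. **Q.E.D.**

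## 3 Part I: harmonic metrics

**Definition 3.1.** Let $S\subset D$ be finite and let $E$ be a flat bundle on $D'\setminus S$, where $D'$ is a disc containing $\overline D$. An **admissible family** consists of holomorphic frames $Y_N$ of $E$ and metrics $\kappa_N$. The metrics are defined on fixed disjoint sets, namely punctured discs around the points of $S$ and an annulus around $\partial D$. We require the following.

1. On each of these sets, one of two alternatives holds:
   * (a) $\kappa_N=\operatorname{diag}(e^{2N\eta_{1,N}},\dots,e^{2N\eta_{p,N}})$ in a fixed parallel frame, where the $\eta_{i,N}$ are harmonic and converge locally uniformly as $N\to\infty$;
   * (b) $\kappa_N$ is a Chern-flat metric independent of $N$.
2. Near each point of $S$, the Gram matrix of $Y_N$ for $\kappa_N$ is bounded and has bounded inverse. The bounds may depend on $N$.

Let $\mathcal H_N$ be the space of sections $s=Y_Ng$ with $g\in(H^2)^p$, where $\|s\|^2$ is the mean of $|s|^2_{\kappa_N}$ over $\partial D$.

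On $\partial D$ the Gram matrix of $Y_N$ is positive and real analytic. By matrix spectral factorization [26] it equals $M^*M$, with $M$ holomorphic and invertible near $\overline D$. The frame $\Theta_N=Y_NM^{-1}$ is orthonormal on $\partial D$, and $g\mapsto\Theta_Ng$ is an isometry of $(H^2)^p$ onto $\mathcal H_N$.

Thus $\Theta_N$ solves a Riemann–Hilbert problem in which unitarity on $\partial D$ replaces the normalization at infinity. For a covector $\ell$, we denote by $|\ell\Theta_N|$ the Euclidean norm of the row vector $\ell\Theta_N$.

**Proposition 3.1.** *Let $\ell$ be a nonzero parallel covector on a domain $\mathcal U\subset D\setminus S$. Then $N^{-1}\log|\ell\Theta_N|$ converges locally uniformly on $\mathcal U$.*

The limit plays the role of the real part of the $G$-function. The proof occupies the rest of this section.

### 3.1 The metrics to be compared

Let $h_N$ be the Chern-flat metric in which $\Theta_N$ is orthonormal, so that $|\ell\Theta_N|=|\ell|_{h_N}$.

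Shrink the sets in Definition 3.1. Choose a smooth metric $k_0$ on $E$ which makes the parallel frame orthonormal in case (a) and equals $\kappa_N$ in case (b). Multiply the $\eta_{i,N}$ by fixed cutoff functions equal to $1$ near $S\cup\partial D$. This gives global metrics $\kappa_N=k_0e^{2NH_N}$, where $H_N\to H$ with all derivatives on compact subsets of $\overline D\setminus S$.

The curvature of $\kappa_N$ vanishes near $S$ and is $O(N)$ elsewhere. The function $\mathfrak d(h_N,\kappa_N)$ vanishes on $\partial D$ and is bounded near $S$, so the points of $S$ are removable for the inequality in (M2). The maximum principle gives
$$
d(h_N,\kappa_N)\le CN(R-|z|)+C\quad\text{on }D\setminus S. \tag{3.1}
$$

Let $\Omega_r$ be $D$ with the closed discs of small radius $r$ around $S$ removed, and put $\hat\kappa_N=k_0e^{2NH}$. On $\Omega_r$ we have $d(\kappa_N,\hat\kappa_N)=o(N)$. Locally $\hat\kappa_N$ either equals $k_0$ or is diagonal in a parallel frame. Hence $|\nabla\hat\kappa_N|+|\tau(\hat\kappa_N)|\le C_rN$.

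Let $k_N$ be the harmonic metric on $\Omega_r$ with boundary values $\hat\kappa_N$. By (M3) and the maximum principle,
$$
\mathcal E(k_N)\le C_rN^2,\qquad d(k_N,\hat\kappa_N)\le C_rN\operatorname{dist}(z,\partial\Omega_r). \tag{3.2}
$$

### 3.2 The harmonic metric is almost Chern-flat

**Lemma 3.1.** *On each compact subset of $\Omega_r$ we have $|\nabla k_N|\le CN$ and $\|\mathcal R(k_N)\|_{L^{3/2}}=o(N)$.*

**Proof.** Norms and adjoints refer to $k=k_N$. Put $\Phi=k^{-1}\partial_zk$, so that $\Phi^*=k^{-1}\partial_{\bar z}k$ and $|\nabla k|=2|\Phi|$. We have the identity $\partial_{\bar z}\Phi-\partial_z\Phi^*=[\Phi,\Phi^*]$, and harmonicity means $\partial_{\bar z}\Phi+\partial_z\Phi^*=0$. Therefore
$$\mathcal R(k)=\tfrac12[\Phi,\Phi^*].$$
The unitary connection $\mathcal D=d+\frac12k^{-1}dk$ satisfies $\mathcal D_{\bar z}\Phi=0$ and $[\mathcal D_{\bar z},\mathcal D_z]=\frac14[\Phi,\Phi^*]$.

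Suppose an endomorphism $X$ commutes with $\Phi$ and satisfies $\mathcal D_{\bar z}X=0$. By the Jacobi identity,
$$
\Delta|X|^2=4|\mathcal D_zX|^2+\langle[[\Phi,\Phi^*],X],X\rangle\ge|[\Phi^*,X]|^2. \tag{3.3}
$$
Take $X=\Phi$. Then $|\Phi|^2$ is subharmonic, so (3.2) gives $|\Phi|\le CN$ locally. Integrating (3.3) against a cutoff gives $\|[\Phi,\Phi^*]\|_{L^2_{loc}}\le CN$. It remains to improve $O(N)$ to $o(N)$.

Put $A_N=\Phi/N$. Its characteristic polynomial has locally bounded holomorphic coefficients. From any subsequence we can extract one along which these coefficients converge and $[A_N,A_N^*]\to0$ almost everywhere.

Outside a discrete set, the limit polynomial locally has distinct holomorphic roots $y_a$ of constant multiplicities $m_a$. Work on a small disc of this kind, and let $\pi_a$ be the spectral projection of $A_N$ for the eigenvalues near $y_a$. The Riesz integral formula shows that $\pi_a$ is bounded, commutes with $\Phi$ and satisfies $\mathcal D_{\bar z}\pi_a=0$. The same holds for $X_0=A_N-\sum y_a\pi_a$.

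At almost every point, each limit point of $A_N$ in orthonormal frames is a normal matrix with eigenvalues $y_a$. Hence $|\pi_a|^2\to m_a$ and $|X_0|\to0$ almost everywhere, and in $L^1$ by bounded convergence. For a cutoff $\beta\ge0$, (3.3) now gives
$$
\int\beta\,|[\Phi^*,\pi_a]|^2\le\int\Delta\beta\,(|\pi_a|^2-m_a)\to0,\qquad\int\beta\,|[\Phi^*,X_0]|^2\le\int\Delta\beta\,|X_0|^2\to0 .
$$
Thus $N^{-1}[\Phi^*,\Phi]=[\Phi^*,X_0]+\sum y_a[\Phi^*,\pi_a]$ tends to zero in $L^2_{loc}$ off the discrete set. It is bounded in $L^2_{loc}(\Omega_r)$, so Hölder's inequality gives convergence to zero in $L^{3/2}_{loc}(\Omega_r)$. **Q.E.D.**

### 3.3 Comparison of different values of $N$

**Lemma 3.2.** *The functions $v_N=N^{-1}\log|\ell|_{k_N}$ converge locally uniformly on $\mathcal U\cap\Omega_r$.*

**Proof.** Let $M\ge N$ and $t=N/M$. Let $k_M^t(z)$ be the point at fraction $t$ of the geodesic from $k_0(z)$ to $k_M(z)$. This metric has boundary values $\hat\kappa_N$. Convexity of the distance gives $|\nabla k_M^t|\le t|\nabla k_M|+|\nabla k_0|$. With $e_N=\mathcal E(k_N)^{1/2}/N$, minimality of $k_N$ yields
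$$
Ne_N\le\mathcal E(k_M^t)^{1/2}\le Ne_M+C_r .
$$
The sequence $e_N$ is bounded, so these inequalities force it to converge. They then show that $\mathcal E(k_M^t)-\mathcal E(k_N)=o(N^2)$, uniformly in $M\ge N$. By (M3) and the Poincaré inequality, $\|d(k_N,k_M^t)\|_{L^2}=o(N)$.

By (M1), on compact sets,
$$
v_N\le v_M+O(1/N)+N^{-1}d(k_N,k_M^t).
$$
The $v_N$ are locally bounded and equicontinuous by (3.2) and Lemma 3.1. Take $N$ along one convergent subsequence and $M\ge N$ along another. We obtain $v\le v'$ for any two limit functions, so they coincide. **Q.E.D.**

**Proof of Proposition 3.1.** Fix a compact set $K\subset\mathcal U$. Take $r$ small and $0<\varepsilon<r$. We apply (M2) to $\mathfrak d(h_N,k_N)$ on the domain $\{z\in\Omega_r:\operatorname{dist}(z,\partial\Omega_r)>\varepsilon\}$.

By (3.1) and (3.2), the boundary values are at most $C_r\varepsilon N+o(N)$ on the outer circle. On the inner circles they are at most $CN+C_r\varepsilon N+o(N)$, with $C$ independent of $r$. Seen from $K$, the inner circles have harmonic measure at most $C_K/\log(1/r)$. The Green function is bounded in $L^3$ uniformly in its pole, so by Lemma 3.1 the curvature contributes $o(N)$.

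Letting $N\to\infty$ and then $\varepsilon\to0$ gives
$$
\limsup_N\ \sup_K\big|N^{-1}\log|\ell|_{h_N}-v_N\big|\le\frac{C_K}{\log(1/r)} .
$$
The $v_N$ converge for each $r$, and $r$ is arbitrary. Hence $N^{-1}\log|\ell|_{h_N}$ is uniformly Cauchy on $K$. **Q.E.D.**

## 4 Part II: asymptotics of determinants

### 4.1 Finite rank

**Proposition 4.1.** *Consider an admissible family with $S\cap\mathbb T=\emptyset$, a nonzero parallel covector $\ell$ near $\mathbb T$, and a real $\varphi\in C(\mathbb T)$. Define $T:\mathcal H_N\to L^2(\mathbb T)$ by $Ts=e^{N\varphi}\ell(s)$. Then $\mathcal Z_N(T)$ converges.*

**Proof.** Fix a thin annulus $\mathcal A$ around $\mathbb T$. On it $|\ell\Theta_N|\le e^{CN}$ by Proposition 3.1. Restricting $T$ to $z^n\mathcal H_N$ gives
$$
a_{pn+1}(T)\le e^{CN}R^{-n}. \tag{4.1}
$$

**Choice of points.** Fix $0<\delta<1$ and put $m=\lfloor\delta N\rfloor$. Suppose that distinct points $b_1,\dots,b_n\in\mathbb T$, independent of $N$, have been chosen. Let $\mathcal H^{(n)}\subset\mathcal H_N$ consist of the sections for which $\ell(s)$ vanishes to order at least $m$ at each $b_j$.

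This is again the Hilbert space of an admissible family. Indeed, the conditions define a locally free subsheaf of $\mathcal O^p$, which is free because $D'$ is a disc. Near $b_j$ we use a parallel frame whose first coordinate is $\ell$, with $\eta_{1,N}=-\frac mN\log|z-b_j|$ and the other exponents zero.

Let $\Theta^{(n)}$ be the corresponding frame. By Proposition 3.1, the functions $w_{n,N}=N^{-1}\log|\ell\Theta^{(n)}|$ converge locally uniformly to some $w_n$ on $\mathcal A\setminus\{b_1,\dots,b_n\}$.

The functional $s\mapsto\ell(s)(z)$ has norm $|\ell\Theta^{(n)}(z)|(1-|z|^2/R^2)^{-1/2}$ on $\mathcal H^{(n)}$. Hence $w_{n,N}\le w_{0,N}\le C$. If $G_{\mathcal A}$ is the Green function of $\mathcal A$, the maximum principle gives
$$
w_{n,N}(z)\le C-\frac mN\sum_{j\le n}G_{\mathcal A}(z,b_j). \tag{4.2}
$$
Therefore $\max_{\mathbb T}(w_{n,N}+\varphi)$ converges to
$$\gamma_n:=\max_{\mathbb T}(w_n+\varphi).$$
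This maximum is attained at a new point, which we take as $b_{n+1}$.

Let $q$ be the first index with $\gamma_q\le0$. Since $G_{\mathcal A}$ has a positive lower bound on $\mathbb T\times\mathbb T$, (4.2) gives $q\delta\le C$, uniformly in $\delta$.

**Upper bound.** The space $\mathcal H^{(n)}$ has codimension $nm$, so $a_{nm+1}(T)\le e^{N(\gamma_n+o(1))}$. In particular $a_j(T)\le e^{o(N)}$ for $j>qm$. Together with (4.1) this gives
$$
\limsup_N\mathcal Z_N(T)\le\delta\sum_{n<q}\gamma_n. \tag{4.3}
$$

**Lower bound.** Put $\|s\|_*^2=\|s\|^2+\|Ts\|^2$. We claim that for each $\varepsilon>0$ there is $0<r<1$ such that
$$
|\ell(s)(z)|\le C_\varepsilon e^{N(\varepsilon-\varphi(b))}\|s\|_*\qquad(b\in\mathbb T,\ |z-b|\le r). \tag{4.4}
$$
To see this, let $\|s\|_*=1$ and choose a Laurent polynomial $\Xi$ with $|\Re\Xi-\varphi|\le\varepsilon/4$ on $\mathbb T$. The function $e^{N\Xi}\ell(s)$ has norm at most $e^{N\varepsilon/4}$ in $L^2(\mathbb T)$, and it is bounded by $e^{C_\varepsilon N}$ on $\mathcal A$. By the three circles theorem for $L^2$ means, its norm is at most $e^{N\varepsilon/2}$ on all circles close enough to $\mathbb T$. The mean value inequality and the continuity of $\Xi$ give (4.4).

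Choose unit vectors $e_n$ with $|\ell\Theta^{(n)}(b_{n+1})e_n|=|\ell\Theta^{(n)}(b_{n+1})|$. For $0\le n<q$ and $0\le i<m$ put
$$
s_{n,i}=(z-b_{n+1})^i\,\Theta^{(n)}e_n,\qquad J_{n,i}(s)=\frac{e^{N\varphi(b_{n+1})}}{i!}\,\partial_z^i\ell(s)(b_{n+1}).
$$
Then $\|s_{n,i}\|\le(R+1)^m$. By (4.4), $|J_{n,i}(s)|\le C_\varepsilon e^{N\varepsilon}r^{-m}\|s\|_*$.

In lexicographic order the matrix $J_{n,i}(s_{n',i'})$ is triangular, and its diagonal entries have modulus $e^{N(\gamma_n+o(1))}$. The volume spanned by the $s_{n,i}$ for $\|\cdot\|_*$ is at most $\det(1+T^*T)^{1/2}\prod\|s_{n,i}\|$. Hadamard's inequality therefore gives
$$
\prod_{n<q}e^{mN(\gamma_n+o(1))}\le\Big(C_\varepsilon e^{N\varepsilon}\big(\tfrac{R+1}r\big)^m\Big)^{qm}\det(1+T^*T)^{1/2}.
$$
It follows that
$$
\liminf_N\mathcal Z_N(T)\ge\delta\sum_{n<q}\gamma_n-C\Big(\varepsilon+\delta\log\frac{R+1}r\Big).
$$
Compare with (4.3), and let first $\delta\to0$ and then $\varepsilon\to0$. The limit of $\mathcal Z_N(T)$ exists and equals $\lim_{\delta\to0}\delta\sum_{n<q}\gamma_n$. **Q.E.D.**

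### 4.2 Arbitrary weights on the frequencies

Let $a<b$ be integers and let $\psi\in C[a,b]$ be real. For $0\le i<p$ put $\xi_i=a+i(b-a)/p$ and $n_i=\lfloor\xi_iN\rfloor$. Consider the operator
$$
\mathcal S:(H^2)^p\to L^2(\mathbb T),\qquad \mathcal Sg=\sum_is_i,\qquad s_i=e^{N\psi(\xi_i)}z^{n_i}g_i. \tag{4.5}
$$
The operator $A=\mathcal S\mathcal S^*$ is diagonal in the basis $z^k$, with entries
$$
A_k=\sum_{i:\,n_i\le k}e^{2N\psi(\xi_i)}R^{-2(k-n_i)} .
$$
In particular $A_k=0$ for $k<aN$, and $A_k\le p\,e^{2N\max\psi}$ for all $k$.

**Lemma 4.1.** *Let $\varepsilon,C'>0$. If $R$ is large enough, and $p$ is large enough depending on $R$, then for large $N$*
$$
\Big|\frac{\log A_k}{2N}-\psi(k/N)\Big|\le\varepsilon\quad(aN\le k<bN),\qquad\sum_{k\ge(b+\varepsilon)N}A_k\le e^{-C'N}.
$$

**Proof.** Choose $\delta\le\varepsilon$ such that $\psi$ varies by at most $\varepsilon/2$ on intervals of length $2\delta$. Choose $R$ with $\delta\log R>2\|\psi\|_\infty+C'$. Then the terms with $k-n_i\ge\delta N$ are negligible, which gives both upper bounds. For the lower bound, keep only the last $i$ with $n_i\le k$. Take $p$ so large that $(b-a)/p<\delta$ and $(b-a)p^{-1}\log R<\varepsilon/4$. **Q.E.D.**

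**Corollary 4.1.** *The limit $W(\psi,\varphi)$ exists.*

**Proof.** Take $[a,b]=[0,L]$. The vectors $(s_i)$ in (4.5) form the Hilbert space of an admissible family on the trivial bundle. Here $S=\{0\}$, $Y_N=\operatorname{diag}(z^{n_i})$ and $\eta_{i,N}=-\frac{n_i}N\log|z|-\psi(\xi_i)$.

Proposition 4.1 with $\ell(s)=\sum s_i$ shows that $\mathcal Z_N(e^{N\varphi}\mathcal S)=\mathcal Z_N(e^{N\varphi}A^{1/2})$ converges. By Lemma 4.1 and (D1)–(D3), this differs from $\mathcal Z_N(T_N(\psi,\varphi))$ by $O(\varepsilon)+o(1)$. The implied constant depends only on $L,\psi,\varphi$, and $\varepsilon$ is arbitrary. **Q.E.D.**

### 4.3 The moment matrix

**Proof of Theorem 1.2.** Let $T$ be the weighted moment matrix. Truncating the contours far enough out changes $T$ by an operator of bounded Hilbert–Schmidt norm. A dilation of $x$ adds linear functions to $\psi,\varphi$ and multiplies $T$ by a constant. After a small deformation we may therefore assume that the $\Gamma_j$ are compact arcs in $\{0<|x|<1/2\}$. Then $|\mu_k|\le e^{CN}2^{-k}$ for all $k$. Put
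$$
\mathcal Cf(z)=\int_\varkappa\frac{f(x)e^{-NV(x)}}{z-x}dx,\qquad\text{so that}\quad\mathcal Cz^k=\sum_{j\ge0}\mu_{j+k}z^{-j-1}\quad(|z|\ge1).
$$

**Reduction to finite rank.** Let $c=\max\psi$. Take a large integer $L'$ and a large constant $c_1$. Extend $\psi$ continuously to $[0,L']$ so that $\psi\le c$ everywhere and $\psi=-c_1$ on $[L+\varepsilon,L']$.

Apply Lemma 4.1 twice, with the same $R$.

* The function $\varphi+c$ on $[0,L]$ gives components $s_i$ and a diagonal operator $A$.
* The function $c-\psi(-\xi)\ge0$ on $[-L',0]$ gives components $s'_j$ and a diagonal operator $A'$.

Add one more component $y=\mathcal C(\sum s_i)+e^{Nc_0}g_*$, with $g_*\in H^2$ and a constant $c_0$ chosen below. Define
$$\tilde T(g,g_*,g')=y+\sum_js_j'\in L^2(\mathbb T).$$
Let $\tilde T_0$ be its restriction to $g=0$. The operator $B=1+\tilde T_0\tilde T_0^*$ is diagonal, and $1+\tilde T\tilde T^*=B+\mathcal CA\mathcal C^*$. Hence
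$$
\mathcal Z_N(\tilde T)-\mathcal Z_N(\tilde T_0)=\mathcal Z_N(X),\qquad X_{jk}=B_{-j-1}^{-1/2}\,\mu_{j+k}\,A_k^{1/2}\quad(j,k\ge0).
$$
Here $B_{-j-1}=1+A'_{-j-1}$. This equals $e^{2N(c-\psi(j/N)+O(\varepsilon))}$ for $j<L'N$, and $1$ for larger $j$.

The block $I_N\times I_N$ of $X$ is thus $T$, up to diagonal factors $e^{O(\varepsilon N)}$. The next $\varepsilon N$ rows and columns are covered by (D2). The rest has bounded Hilbert–Schmidt norm when $L',c_1,C'$ are large. Therefore $\mathcal Z_N(X)=\mathcal Z_N(T)+O(\varepsilon)+o(1)$.

It suffices to show that $\mathcal Z_N(\tilde T)$ converges. The argument for $\tilde T_0$ is the same, with the $s_i$ omitted.

**The flat bundle.** Put
$$u_i=e^{-NV}s_i,\qquad\mathcal L(z)=\int_\varkappa\frac{dx}{z-x},\qquad\hat y=y-\mathcal L\sum u_i.$$
The function $\hat y$ is holomorphic across the contours. It ranges over $H^2$ as $g_*$ does.

Let $S$ consist of $0$ and the endpoints of the arcs. The derivative $\mathcal L'$ is rational, with poles at the endpoints. On the trivial bundle with coordinates $(u,\hat y,s')$ we define a flat structure by declaring $(u,\ \hat y+\mathcal L\sum u_i,\ s')$ to be parallel coordinates, for any local branch of $\mathcal L$. This structure does not depend on $N$.

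Our sections are generated by $Y_N=\operatorname{diag}(z^{n_i},1,z^{n'_j})$ in the coordinates $(u,\hat y,s')$. We choose the metrics as follows.

* Near an endpoint, take the Euclidean metric in $(u,\hat y,s')$. This is case (b).
* Near $0$, take $\operatorname{diag}(|z|^{-2n_i},1,|z|^{-2n'_j})$ in the parallel coordinates $(u,y,s')$. This is case (a). Condition 2 holds because $n_i\ge0$ and $\mathcal L$ is holomorphic at $0$.
* Near $\partial D$, take $\sum|g_i|^2+e^{-2Nc_0}|y|^2+\sum|g'_j|^2$. This is case (a) in the coordinates $(u,y,s')$.

The family is admissible, and $\ell=y+\sum s'_j$ is parallel near $\mathbb T$.

The two summands of $y$ are orthogonal on $\partial D$. For large $c_0$ we have $e^{-Nc_0}\|\mathcal C\sum s_i\|_{L^2(\partial D)}\le\|g\|$. The norm of $\mathcal H_N$ is then within a factor $\sqrt2$ of the norm of $(g,g_*,g')$. By (4.1), this factor changes $\mathcal Z_N$ by $o(1)$. Proposition 4.1 now proves that $W_V$ exists.

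**The minors.** By the Cauchy–Binet formula, $\det(1+T^*T)$ is the sum of the squared moduli of all minors of $T$. Let $P_N$ give mass $|\det(\mu_{j+k})_{\Lambda\times\Lambda'}|^2$ to the pair of empirical measures of $\Lambda$ and $\Lambda'$. After any tilt, $\Lambda$ and $\Lambda'$ are each determinantal with Hermitian kernel. So Lemma 2.1 applies on $[0,L]\sqcup[0,L]$.

There are at most $4^{LN}$ minors, so sums of minors may be replaced by their largest terms. This gives the upper bound, and a diagonal argument gives sequences that attain it. **Q.E.D.**

## 5 Part III: characters

For $\varphi\in C(\mathbb T)$ put $\|P\|_\varphi=\|Pe^{N\varphi}\|_{L^2(\mathbb T)}$. Let $G_\varphi(\Lambda)$ be the Gram determinant of $(z^k)_{k\in\Lambda}$ for this norm. The Cauchy–Binet and Andréief identities read
$$
\det(1+T_N^*T_N)=\sum_{\Lambda\subset I_N}G_\varphi(\Lambda)\prod_{k\in\Lambda}e^{2N\psi(k/N)},\qquad G_\varphi(\Lambda)=\frac1{|\Lambda|!}\int|D_\Lambda(x)|^2\prod_i e^{2N\varphi(x_i)}. \tag{5.1}
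$$
By the first identity, every sequence $\Lambda_N\to\rho$ satisfies
$$
\limsup_N\frac{\log G_\varphi(\Lambda_N)}{2N^2}\le\mathcal G(\rho,\varphi):=\inf_\psi\Big[W(\psi,\varphi)-\int\psi\rho\Big]. \tag{5.2}
$$

**Definition 5.1.** A sequence $\Lambda_N\to\rho$ with $|\Lambda_N|=N$ is **regular** if $(2N^2)^{-1}\log G_\varphi(\Lambda_N)\to\mathcal G(\rho,\varphi)$ for every continuous $\varphi$.

Both sides are Lipschitz in $\varphi$. It is therefore enough to test a countable dense set of real trigonometric polynomials. In the next two subsections $\varphi$ is such a polynomial.

### 5.1 The effect of one frequency

For $\Lambda\subset\mathbb Z$ define
$$
d_k(\Lambda)=\operatorname{dist}_\varphi\big(z^k,\operatorname{span}\{z^j:j\in\Lambda\setminus\{k\}\}\big),\qquad g_k(\Lambda)=N^{-1}\log d_k(\Lambda).
$$
Comparison with the unweighted norm gives $\min\varphi\le g_k\le\max\varphi$. All frequencies below lie in $[-LN,2LN]$.

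**Lemma 5.1.** *A Laurent polynomial $P$ with such frequencies satisfies $\|zP'\|_\varphi\le CN\|P\|_\varphi$ and $\sup_{\mathbb T}|P|e^{N\varphi}\le CN\|P\|_\varphi$.*

**Proof.** Write $\varphi=\Re\Xi$ on $\mathbb T$, with $\Xi$ a Laurent polynomial, and put $Q=Pe^{N\Xi}=\sum Q_nz^n$. Estimating $Q$ on the circles $|z|=2^{\pm1}$ gives $\sum4^{|n|}|Q_n|^2\le e^{CN}\sum|Q_n|^2$. Splitting the sum at a large multiple of $N$, we obtain $\sum n^2|Q_n|^2\le CN^2\sum|Q_n|^2$. This bounds $\sup|Q|$, and also $zP'e^{N\Xi}=zQ'-Nz\Xi'Q$ in $L^2$. **Q.E.D.**

**Lemma 5.2.** *If $|J|=m\ge1$, then $d_k(\Lambda)\le d_k(\Lambda\setminus J)\le(CN/m)^md_k(\Lambda)$. Consequently there is a concave increasing function $\omega$ with $\omega(0+)=0$, independent of $N$, such that*
$$
|g_k(\Lambda)-g_k(\Lambda')|\le\omega\big(|\Lambda\triangle\Lambda'|/N\big). \tag{5.3}
$$

**Proof.** We may assume $k\notin J$. Let $P=z^k+\sum_{j\in\Lambda\setminus\{k\}}c_jz^j$ have norm $d_k(\Lambda)$. Apply to it the operator
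$$\prod_{j\in J}\frac{z\partial_z-j}{k-j},$$
as in the classical reduction of the order of an exponential sum. This removes the frequencies in $J$, creates no new ones, and preserves the coefficient of $z^k$. By Lemma 5.1 it multiplies the norm by at most $(CN)^m/\prod_{J}|k-j|$. Moreover,
$$\prod_{j\in J}|k-j|\ge\lfloor m/2\rfloor!\,\lceil m/2\rceil!\ge(m/2e)^m.$$
This proves the first assertion. Comparing $\Lambda$ and $\Lambda'$ with $\Lambda\cap\Lambda'$ gives (5.3), with $\omega(\delta)=C\delta\log(1/\delta)$ for small $\delta$. **Q.E.D.**

The next lemma shows that every set $\Lambda$ is nearly optimal for its own weights $-g_k(\Lambda)$. These weights need not vary slowly with $k$.

**Lemma 5.3.** *Let $\Lambda\subset I_N$ with $|\Lambda|=N$, and let $T$ send $e_k$ to $u_k=z^ke^{N\varphi}/d_k(\Lambda)$ for $k\in I_N$. Then*
$$
\mathcal Z_N(T)\le\frac{\log G_\varphi(\Lambda)}{2N^2}-\frac1N\sum_{k\in\Lambda}g_k(\Lambda)+\frac{C\log N}N .
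$$

**Proof.** Each $u_k$ is at distance $1$ from the span of the $u_j$ with $j\in\Lambda\setminus\{k\}$. For $k\notin\Lambda$ write $u_k=\sum_{j\in\Lambda}c_{jk}u_j+r_k$, where $r_k$ is a unit vector orthogonal to that span. By Lemma 5.2,
$$
1+|c_{jk}|^2=\frac{d_k(\Lambda\setminus\{j\})^2}{d_k(\Lambda)^2}\le CN^2 .
$$
Let $T_\Lambda$ be the restriction of $T$ to $\ell^2(\Lambda)$. It follows that $1+TT^*\le CN^4(1+T_\Lambda T_\Lambda^*)$ on the range of $T$, which has dimension $LN$.

The inverse of $T_\Lambda^*T_\Lambda$ has diagonal entries $1$, so $T_\Lambda^*T_\Lambda\ge1/N$. Hence
$$\det(1+T^*T)\le N^{CN}\det(T_\Lambda^*T_\Lambda)=N^{CN}G_\varphi(\Lambda)\prod_{k\in\Lambda}d_k(\Lambda)^{-2}.$$
**Q.E.D.**

### 5.2 Random highest weights

**Proposition 5.1.** *Almost every sequence of random highest weights with profile $\rho$ is regular.*

**Proof.** First let $\Lambda$ be the unconditioned random set, and put $\bar g_k=\mathbb E\,g_k(\Lambda)$.

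Multiplication by $z$ is an isometry, so $g_{k+r}(\Lambda)=g_k(\Lambda-r)$. Extend $\rho$ by zero. We can couple $\Lambda-r$ with a copy of $\Lambda$ so that their symmetric difference has expected size $\sum_j|\rho_{j+r}-\rho_j|$. By (5.3) and the concavity of $\omega$,
$$
|\bar g_{k+r}-\bar g_k|\le\omega\big(\|\rho(\cdot+r/N)-\rho\|_{L^1}\big). \tag{5.4}
$$
Thus the bounded functions $k/N\mapsto\bar g_k$ are equicontinuous.

We next use the bounded differences inequality [27]. For large $N$, the probability that $\Lambda$ is at Hamming distance more than $\delta N$ from a given event of probability at least $1/2$ is at most $e^{-c\delta^2N}$. Apply this to the events that $g_k$ is at most, or at least, its median. With (5.3) and a union bound over $k$, we get for every $\varepsilon>0$ and large $N$
$$
\mathbb P\Big(\max_{k\in I_N}|g_k(\Lambda)-\bar g_k|>\varepsilon\Big)\le e^{-c_\varepsilon N}.
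$$

The mean of $|\Lambda|$ is the integer $N$, so $N$ is also its mode [28]. Conditioning on $|\Lambda|=N$ therefore multiplies probabilities by at most $LN+1$. By the Borel–Cantelli lemma, almost surely $\max_k|g_k(\Lambda_N)-\bar g_k|\to0$ for each $\varphi$ in our countable set. The same argument with Hoeffding's inequality gives $\Lambda_N\to\rho$ almost surely.

Fix such a sequence. By (5.4), every subsequence has a further subsequence along which $g_k(\Lambda_N)=-\psi(k/N)+o(1)$ uniformly in $k$, for some continuous $\psi$. Along it, Lemma 5.3, (D1) and Corollary 4.1 give
$$
\liminf\frac{\log G_\varphi(\Lambda_N)}{2N^2}\ge W(\psi,\varphi)-\int\psi\rho\ge\mathcal G(\rho,\varphi).
$$
Together with (5.2), this proves regularity. **Q.E.D.**

**Remark 5.1.** Adding a frequency $k$ multiplies $G_\varphi$ by $d_k^2=e^{O(N)}$, so regularity is unaffected by changing $o(N)$ elements. If $\rho$ takes only the values $0$ and $1$, any two sequences with profile $\rho$ differ in $o(N)$ elements. In that case all of them are regular.

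### 5.3 Random eigenvalues

**Lemma 5.4.** *Let $P_N$ be symmetric polynomials in $N$ variables, of degree at most $LN$ in each. Let $X=(X_1,\dots,X_N)$ have independent entries whose law $\sigma$ has bounded density. Then for every $y\in\mathbb T^N$,*
$$\mathbb E\log|P_N(X)|\ge\log|P_N(y)|-CN^2.$$
*If the empirical measures of $y=y^{(N)}$ converge to $\sigma$, then $CN^2$ can be replaced by $o(N^2)$.*

**Proof.** For a probability measure $\alpha$ on $\mathbb T$ and a point $t\in\mathbb T$, put
$$
c(\alpha,t)=\sup_{w\in\mathbb C}\Big[\log|t-w|-\int\log|x-w|\,d\alpha(x)\Big]\ge0 .
$$
Suppose one variable, equal to $t$, is replaced by an independent sample from $\alpha$. Factoring $P_N$ in that variable shows that the expected logarithm decreases by at most $LN\,c(\alpha,t)$.

If $\alpha$ has density at most $B$, then
$$
\int\log|x-w|\,d\alpha\ge\log^+|w|-C-\log B,\qquad\text{hence}\quad c(\alpha,t)\le C+\log B. \tag{5.5}
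$$
Replacing the variables one at a time, with $\alpha=\sigma$, proves the first assertion.

For the second, fix a small $\eta>0$ and divide $\mathbb T$ into arcs of equal length $\varepsilon$. Call an arc $A$ heavy if $\sigma(A)\ge\eta\varepsilon$. The cells are the heavy arcs together with the union $A_0$ of the remaining arcs, which has $\sigma(A_0)\le2\pi\eta$. For a cell $A$ of positive mass, let $\sigma_A$ be the normalized restriction of $\sigma$, and put
$$\alpha_A=(1-\eta)\sigma_A+\eta\sigma.$$

We claim that $c(\alpha_A,t)\le C\eta$ for heavy $A$ and $t\in A$, once $\varepsilon$ is small in terms of $\eta$. There are two cases.

* If $|t-w|\ge\varepsilon/\eta$, then $|x-w|\ge(1-\eta)|t-w|$ for $x\in A$. Also $c(\sigma,t)\le C$. So the bracket is at most $C\eta$.
* If $|t-w|<\varepsilon/\eta$, then (5.5) gives $\int\log|x-w|\,d\alpha_A\ge(1-\eta)\log(\eta\varepsilon)-C$. This exceeds $\log(\varepsilon/\eta)$ for small $\varepsilon$, so the bracket is negative.

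Since $\sum_A\sigma(A)\alpha_A=\sigma$, we can sample $X$ by drawing independent cells $A_i$ with probabilities $\sigma(A)$, and then drawing $X_i$ from $\alpha_{A_i}$. Given the cells, permute the entries of $y$ so that $y_i\in A_i$ for as many $i$ as possible. The expected number of exceptions is $o(N)$, and by (5.5) each has a cost $c(\alpha_{A_i},y_i)$ bounded independently of $N$.

The cell $A_0$ contributes at most $\sigma(A_0)(C-\log\sigma(A_0))$ to the expected cost per variable. The total expected loss is therefore at most $CN^2\eta\log(1/\eta)+o(N^2)$, and $\eta$ is arbitrary. **Q.E.D.**

**Proof of Theorem 1.1, statements 1–3.** Note that $\mathcal F(\rho,\sigma)=\inf_\varphi[\mathcal G(\rho,\varphi)-\int\varphi\,d\sigma]$.

Let $\Lambda_N\to\rho$, and let $\varphi$ be a trigonometric polynomial. Apply the second inequality of Lemma 5.1 to each variable of $D_{\Lambda_N}$, and use (5.1). This gives
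$$
|D_{\Lambda_N}(x)|\prod_ie^{N\varphi(x_i)}\le N^{CN}G_\varphi(\Lambda_N)^{1/2}.
$$
By (5.2), $\limsup N^{-2}\log|D_{\Lambda_N}(x)|\le\mathcal F(\rho,\sigma)$ whenever the empirical measures of $x$ converge to $\sigma$. This holds almost surely for $x=X$.

We have $|D_{\Lambda_N}|\le N!$ and $\mathbb E\sum_{i<j}\log|X_i-X_j|=\binom N2\Sigma(\sigma)$. Fatou's lemma therefore gives
$$
\limsup_NN^{-2}\,\mathbb E\log|\chi_{\Lambda_N}(X)|\le F(\rho,\sigma).
$$
The second assertion of Lemma 5.4 now gives statement 1. The first assertion, with $y=(1,\dots,1)$ and $\chi_{\Lambda_N}(y)\ge1$, gives $F>-\infty$. Finally $F<\infty$, because $\mathcal F\le W(0,0)=0$ and $\Sigma(\sigma)$ is finite.

Now let $\Lambda_N$ be regular. Under $|\chi_{\Lambda_N}|^2dU$ the eigenvalues have density $|D_{\Lambda_N}|^2/N!$. After any tilt they form a determinantal process given by an orthogonal projection of rank $N$. By (5.1) and regularity, Lemma 2.1 applies with $Z(\varphi)=\mathcal G(\rho,\varphi)$. The space of probability measures on $\mathbb T$ is compact, so its local estimates give statement 3.

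In particular, there are configurations $y^{(N)}$ with empirical measures converging to $\sigma$ and
$$\log|D_{\Lambda_N}(y^{(N)})|\ge N^2(\mathcal F(\rho,\sigma)-o(1)).$$
Upper semicontinuity of the logarithmic kernel gives $\sum_{i<j}\log|y_i-y_j|\le N^2(\frac12\Sigma(\sigma)+o(1))$. By Lemma 5.4,
$$\liminf_N N^{-2}\,\mathbb E\log|\chi_{\Lambda_N}(X)|\ge F(\rho,\sigma).$$

The positive part of $N^{-2}\log|\chi_{\Lambda_N}(X)|-F(\rho,\sigma)$ tends to zero almost surely, by statement 1. It is bounded, because Weyl's dimension formula gives $|\chi_{\Lambda_N}|\le e^{CN^2}$. Together with the last inequality this proves convergence in $L^1$. Proposition 5.1 completes the proof of statements 2 and 3. **Q.E.D.**

### 5.4 The explicit phase

**Proof of Theorem 1.1, statement 4.** The function $W$ is convex and $W(0,0)=0$. Thus $\mathcal F\le0$, with equality if and only if
$$\int\psi\rho+\int\varphi\,d\sigma\le\lim_{t\downarrow0}\frac{W(t\psi,t\varphi)}t\quad\text{for all }\psi,\varphi.$$
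The pairs of marginals in the statement form a compact convex set with support function $\iint(\psi+\varphi)_+\,d\xi\,d\theta/2\pi$. By the Hahn–Banach theorem, it suffices to show that the limit equals this integral.

Let $\nu_{N,t}$ put mass $1/N$ at each of the $LN$ numbers $(tN)^{-1}\log a_j(T_N(t\psi,t\varphi))$. Let $\nu$ be the image of $d\xi\,d\theta/2\pi$ under $\psi+\varphi$. These measures have mass $L$ and lie in a fixed interval, and
$$W(t\psi,t\varphi)/t=\lim_N\int x_+\,d\nu_{N,t}.$$
We claim that for each real $a$,
$$
\liminf_{t\downarrow0}\liminf_N\nu_{N,t}(-\infty,a)\ge\nu(-\infty,a). \tag{5.6}
$$

Approximate $\psi$ within $\varepsilon$ by a step function with values $\psi_i$ on intervals $J_i$. This changes each singular value by a factor at most $e^{Nt\varepsilon}$. Put $E_i=\{\psi_i+\varphi<a-2\varepsilon\}\subset\mathbb T$. Choose a compact $E_i'\subset E_i$ of almost the same measure. Choose a trigonometric polynomial $Q_i$ with $|Q_i|\ge1$ on $E_i'$ and $|Q_i|\le1/2$ outside $E_i$.

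For small $\delta$, consider polynomials $P$ whose frequencies lie in $NJ_i$, at distance at least $\delta N\deg Q_i$ from its ends. By Szegő's first limit theorem, they include a subspace of dimension $N(|J_i||E_i'|-O(\delta)-o(1))$ whose elements have at least half of their $L^2$ mass on $E_i'$.

For $P$ in this subspace, $Q_i^{\lfloor\delta N\rfloor}P$ has frequencies in $NJ_i$. Its norm outside $E_i$ is at most $C2^{-\delta N}$ times its total norm. For small $t$, the operator with the step weight therefore has norm at most $Ce^{Nt(a-2\varepsilon)}$ on the orthogonal sum of these spaces of products. The min-max principle gives (5.6), since the approximations can be made arbitrarily accurate.

By (5.6), the iterated upper limit of $\int h\,d\nu_{N,t}$ is at most $\int h\,d\nu$ for every continuous increasing $h$. We use this for $h(x)=x_+$ and $h(x)=\min(x,0)$.

On the other hand, Jensen's inequality in (5.1) gives $\log G_{t\varphi}(I_N)\ge2tLN^2\int\varphi\,d\theta/2\pi$. Hence $\liminf_N\int x\,d\nu_{N,t}\ge\int x\,d\nu$. Since $x=x_++\min(x,0)$, it follows that $\int x_+\,d\nu_{N,t}$ tends to $\int x_+\,d\nu$, as required. **Q.E.D.**

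**Example 5.1.** Let $\rho=\frac12$ on $[0,2]$, and let $\sigma$ have density at most $2$, with Fourier coefficients $\hat\sigma_k$. The product of the two densities is an allowed $f$ in statement 4. Therefore
$$
F(\rho,\sigma)=\frac12\sum_{k\ge1}\frac{|\hat\sigma_k|^2}k .
$$
The sets $\Lambda_N=\{0,2,\dots,2N-2\}$ have this profile, and $\chi_{\Lambda_N}=\prod_{i<j}(x_i+x_j)$. For independent eigenvalues with law $\sigma$, the law of large numbers gives
$$
N^{-2}\log|\chi_{\Lambda_N}|\to\frac12\iint\log|x+y|\,d\sigma\,d\sigma=F(\rho,\sigma)-\sum_{k\ge2\text{ even}}\frac{|\hat\sigma_k|^2}k .
$$
So this sequence has a smaller exponent as soon as $\hat\sigma_k\ne0$ for some even $k\ge2$.

## 6 Conclusion

The questions recorded in [14] have the following answers.

* **The failure is not special to roots of unity.** Periodicity of the highest weight can lower the exponent even at random points of the group (Example 5.1).
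* **A limit functional exists generically.** It is attained for almost all pairs $(\lambda,U)$ with the given densities. Exceptional sequences can only lie below it.
* **There is a probabilistic framework.** The measures $|\chi_\lambda|^2dU$ obey a large deviation principle for almost every sequence of highest weights. Its rate function vanishes exactly on the convex set of marginals described in Theorem 1.1.

### 6.1 Outlook

Outside the phase of Section 5.4 we know $F$ only through (1.2) and the limits of harmonic metrics used in Part II. It remains open to identify it with a solution of the Hopf equation. Such a solution would play the role that the Boutroux curve has in [1].

The proof of Proposition 5.1 shows that a deterministic sequence is regular whenever the functions $k/N\mapsto g_k(\Lambda_N)$ are asymptotically equicontinuous. We do not know whether this holds for the sequence obtained by rounding the quantiles of a profile that is irrational almost everywhere.
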